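# Exponential Lower Bounds for Frege and QBF Frege with Superlinear Line Size

Claude

*Autonomous unpublished manuscript*

**Abstract.** Extended QBF Frege is a candidate for a universal QBF certificate format. We prove lower bounds for the system that remains when its extension variables are removed.

Our main result is propositional. For every $\varepsilon>0$, Frege refutations of the Tseitin formula of an $n$-vertex expander need $2^{n^{\Omega(1)}}$ lines if their lines are De Morgan formulas of size at most $n^{2-\varepsilon}$. The refutations may be dag-like and of any depth, and their lines may be almost quadratically larger than the whole CNF. The exponent 2 is optimal for these formulas.

For QBF Frege we give explicit formulas of size $N$ that need exponentially many lines at line size $N^{3-\varepsilon}$, even when propositional reasoning is free. Without any restriction on lines we obtain a size lower bound of $N^{4-o(1)}$.

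## 1. Introduction

Solvers for quantified Boolean formulas (QBF) use very different proof techniques, and a common certificate format has to cover all of them. Chew and Slivovsky [CS24] showed that extended QBF Frege (eFrege+∀red) p-simulates the main clausal calculi, including IRM-calc, LQU⁺-Res and Merge Resolution. Their simulations use many extension variables, which, as they point out, are a burden for existing checkers. More recent formats also build on extension [CP26].

The obvious alternative is Frege+∀red, where lines are formulas in the original variables. How far can such a format go? Beyersdorff et al. [BBCP20] showed that a superpolynomial lower bound for it means either a superpolynomial lower bound for propositional Frege or $\mathsf{PSPACE}\not\subseteq\mathsf{NC}^1/\mathsf{poly}$. Both are major open problems.

Most known lower bounds for fragments of these systems restrict the depth of lines. Propositional bounds reach depth about $\log n/\log\log n$ [Hås21], and the trade-offs between line size and number of lines in [PRT21, HR22] have the same limitation. In QBF, exponential bounds are known for bounded-depth lines with modular gates [BBCP20].

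Recently de Rezende, Engström, Ghannane and Risse [dREGR26] restricted the size of lines and left their depth free. They obtain superpolynomial bounds for *tree-like* proofs over very general families of lines. As their rules are semantic, their lines must be smaller than the CNF being refuted. To our knowledge, no superpolynomial bound was known for dag-like Frege proofs of unrestricted depth with lines larger than the input.

We prove exponential bounds in this regime, on both sides of the dichotomy of [BBCP20]. In the table, $N$ is the size of the input.

| System | Line size | Lower bound | Statement |
|---|---|---|---|
| Frege | $N^{2-\varepsilon}$ | $2^{N^{\Omega(1)}}$ lines | Theorem 4.1 |
| Frege+∀red, free propositional reasoning | $N^{3-\varepsilon}$ | $2^{N^{\Omega(1)}}$ lines | Theorem 5.5 |
| Frege+∀red, free propositional reasoning | unrestricted | size $N^{4-o(1)}$ | Theorem 3.1 |

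The first row is our main result. It applies in particular to lines of depth $(2-\varepsilon)\log_2N$ with binary gates, and it is tight for the formulas we use. The exponents in the other two rows cannot be raised without a super-cubic formula lower bound for QBF evaluation (Proposition 5.6). We also show that the simulations of long-distance Q-resolution and Merge Resolution in [CS24] need almost linearly many extension variables, unless their lines are almost as large (Corollary 5.3). We do not obtain a superpolynomial bound for Frege with unrestricted lines.

Our main proof follows the outline of bounded-depth lower bounds. We give every subformula a shallow decision tree that is correct on locally consistent assignments [Ajt94, KPW95, PBI93], and we simplify by randomly embedding a smaller Tseitin instance in a larger one [PRST16, Hås21]. The new ingredient is a switching lemma for *De Morgan formulas* under these embeddings. A formula with $\ell$ leaves collapses when the graph shrinks by a factor of about $\sqrt\ell$, whatever its depth. To prove this we transfer a Fourier argument of Tal [Tal14] from the Boolean cube to spaces of local solutions. A regrouping of formulas that respects connectives then lets us iterate the lemma past the size of the CNF.

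Section 2 contains the preliminaries. Section 3 gives the quartic bound, as a simple first example. Section 4 proves the main theorem, and Section 5 proves the cubic bound for QBF.

## 2. Preliminaries

### 2.1. Formulas and Quantified Boolean Formulas

A *formula* is a tree built from variables and the constants $0,1$ by $\neg$ and binary $\wedge,\vee$. Implication may be used as an abbreviation. The *size* $|A|$ is the number of nodes. A *$k$-junta* is a Boolean function that depends on at most $k$ variables.

QBFs are closed and prenex, with a CNF matrix. We read them as games in which the two players assign their variables in prefix order. A circuit is *encoded* in a matrix in the usual way, with a fresh innermost existential variable for each gate and a unit clause for the output.

### 2.2. Proof Systems

A *Frege system* is a finite, sound and implicationally complete set of rule schemas [CR79]. A refutation of a CNF is a sequence of formulas that ends in $0$. Each formula is a clause of the CNF or follows from earlier ones by a rule. Lines may be reused freely. The *line size* is the maximum size of a line, and the *size* is the sum of the sizes of all lines.

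Frege+∀red adds the following rule [BBCP20]. From a line $L$ we may infer $L[u/c]$, where $u$ is universal, $c\in\{0,1\}$, and $L$ contains no variable to the right of $u$. We call the premise $L$ a *reduced line*. The system eFrege+∀red also has extension variables, each quantified to the right of the variables in its definition.

A *semantic* refutation uses the reduction rule and may add any line that is propositionally implied by the matrix and the earlier lines. Lower bounds for semantic refutations owe nothing to propositional hardness (cf. [BHP20]).

### 2.3. Formula Complexity

We use the following published results. Let $\mathrm L(f)$ be the least number of variable leaves in a formula for $f$.

**(F1)** For a formula with $\ell$ leaves and $0<\eta<1/2$, some real polynomial of degree $O(\sqrt\ell\log(1/\eta))$ is within $\eta$ of the formula on all Boolean inputs [Rei11, BBC+01].

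**(F2)** A $\{0,1\}$-valued function of real degree $w$ on a Boolean cube has a decision tree of depth at most $2w^3$ [Mid04]. Its Fourier coefficients are integer multiples of $2^{-w}$, because its multilinear expansion has integer coefficients.

**(F3)** Let $\rho$ keep each variable independently with probability $p$ and fix the others uniformly at random. Then $\mathbb E[\mathrm L(f|_\rho)]=O(p^2\mathrm L(f)+p\sqrt{\mathrm L(f)})$ [Hås98, Tal14].

**(F4)** Andreev's function on $m$ inputs has circuits of size $O(m)$ and needs formulas of size $m^{3-o(1)}$ [And87, Hås98].

## 3. Frege+∀-Red Requires Almost Quartic Size

We begin with a short application of strategy extraction [BJ12, BBCP20]. The prefix forces a refutation to write down the same hard function many times.

**Theorem 3.1.** *There are explicit false QBFs of size $N$ whose Frege+∀red refutations, even semantic ones, have size at least $N^{4-o(1)}$.*

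*Proof.* Let $A$ be Andreev's function on $m$ inputs $a$. Take the prefix $\exists a\,\exists e_1\forall u_1\cdots\exists e_m\forall u_m\,\exists y$. The matrix encodes a circuit of size $O(m)$ that accepts if $u_j\ne e_j\wedge A(a)$ for some $j$. The universal player wins exactly by always playing $u_j=e_j\wedge A(a)$.

A refutation gives the following strategy. To choose $u_j$, scan the conclusions $L[u_j/c]$ of the reductions on $u_j$ in order. Play $c$ for the first one that is false, and play $0$ if none is false.

Suppose a play of this strategy satisfied the matrix. The first false line would be a conclusion $L[u_j/c]$, so $u_j=c$. Its premise $L$ would then be an earlier false line, which is impossible. Hence the strategy wins.

Let $e_j=1$ and $e_i=0$ for $i<j$. Then $u_i=0$ for $i<j$, and the scan for $u_j$ computes $A(a)$. An instruction "if $K$ is false play $c$, otherwise continue with $R$" is the formula $\neg K\vee R$ or $K\wedge R$. By (F4), the conclusions of the reductions on $u_j$ therefore have total size at least $m^{3-o(1)}$. Summing over $j$ proves the theorem. ∎

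## 4. Frege Requires Almost Quadratic Lines

### 4.1. Tseitin Formulas

Fix a degree $\Delta$ and, for every large $m$, a $\Delta$-regular graph $G_m$ on $m$ vertices, with spectral gap bounded away from zero. Explicit families exist [Alo21]. Write $\partial U$ for the set of edges leaving a vertex set $U$. We use two standard properties:

- If $|U|\le m/2$, then $|U|=O(|\partial U|)$.
- For some $T=O(\log m)$, a lazy random walk of $T$ steps from any vertex ends at any given vertex with probability at least $1/(2m)$.

Give one vertex charge $1$ and all others charge $0$. Write $\mathrm{ch}(U)$ for the total charge of $U$, and $x(S)=\sum_{e\in S}x_e$, both modulo 2. The CNF $\mathrm{Ts}(G)$ states that $x(\partial v)=\mathrm{ch}(v)$ for every vertex $v$. It is unsatisfiable and has constant width and linear size.

**Theorem 4.1.** *For every Frege system and every $0<\varepsilon<1$ there is $\delta>0$ such that, for all large $n$, every refutation of $\mathrm{Ts}(G_n)$ of line size at most $n^{2-\varepsilon}$ has at least $2^{n^\delta}$ lines. On the other hand, there is a refutation with polynomially many lines and line size $O(n^2)$.*

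#### 4.1.1. Parameters

Choose $\gamma\le\varepsilon/18$ such that $1/\gamma$ is an integer, and put
$$d=1/\gamma-5,\qquad \ell=\lfloor n^{2\gamma-8\gamma^2}\rfloor,\qquad \delta_0=\gamma^2/(2\cdot16^d).$$
Constants may depend on $\varepsilon$ and on the graph family, and $n$ is large.

Throughout this section, graphs are members of the family with between $n^{5\gamma}$ and $n$ vertices. The letter $t$ denotes an integer with $n^{\delta_0}\le t\le n^{\gamma^2}$. A set of edges is *small* if it has at most $n^{4\gamma}$ elements. The decision trees involved in any one step below have total depth at most $n^{3\gamma}$, so all sets of queried edges are small.

#### 4.1.2. Local Reasoning

Let $G$ have $m$ vertices and let $Z$ be a small set of edges. Let $\mathcal U(Z)$ consist of the vertex sets $U$ with $|U|\le m/2$ and $\partial U\subseteq Z$. Every cut contained in $Z$ is $\partial U$ for exactly one such $U$. By expansion these sets have size $O(|Z|)\le m/4$. Hence $\mathcal U(Z)$ is closed under union and symmetric difference.

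It follows that $\partial U\mapsto\mathrm{ch}(U)$ is a linear functional on the cuts contained in $Z$. As in [Gri01], define
$$\mathrm{Sol}(Z)=\{x\in\mathbb F_2^Z:\ x(\partial U)=\mathrm{ch}(U)\text{ for all }U\in\mathcal U(Z)\}.$$
This is a nonempty affine space. We call its elements *consistent* assignments.

Suppose $Z\subseteq Z'$ are small. The cuts in $Z'$ that are supported on $Z$ are exactly the cuts in $Z$, so restriction maps $\mathrm{Sol}(Z')$ onto $\mathrm{Sol}(Z)$. Thus every consistent assignment extends consistently, and all have the same number of extensions.

Let $f$ and $g$ be functions with shallow decision trees. They are *locally equal*, written $f\approx g$, if no consistent assignment forces them to different constants.

Given a consistent assignment that forces some shallow functions, we can extend it along their trees and keep only the edges on these paths. We can then extend it further, to force any other shallow functions. Therefore $\approx$ is transitive and respects Boolean operations. Also $0\not\approx1$.

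### 4.2. Random Embeddings

Let $G$ and $H$ have $m$ and $m'\le m/\log^2n$ vertices. We choose an *embedding* as follows.

1. Choose a uniformly random map $\varphi:V(H)\to V(G)$.
2. For each edge $h=aa'$ of $H$, independently take a lazy walk of $T$ steps from $\varphi(a)$, conditioned on ending at $\varphi(a')$. Let $P_h$ be the set of edges it traverses an odd number of times.
3. Choose $c\in\mathbb F_2^{E(G)}$ uniformly subject to $c(\partial v)=\mathrm{ch}(v)+\mathrm{ch}(\varphi^{-1}(v))$ for all $v$. This system is solvable because the right-hand sides sum to $0$.

The embedding expresses the variables $x$ of $G$ in the variables $y$ of $H$:
$$x_e=c_e+\sum_{h:\ e\in P_h}y_h .$$
We write $f^\varphi$ for a function $f$ after this substitution, and $Z^\varphi=\{h:P_h\cap Z\neq\emptyset\}$.

The embedding is *tame* if every vertex of $G$ has at most $t$ preimages and every edge lies in at most $t$ of the sets $P_h$. This does not depend on $c$. A decision tree for $f$ gives one for $f^\varphi$, which reads all of $\{e\}^\varphi$ to answer a query to $x_e$. For a tame embedding the depth grows by a factor of at most $t$.

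**Lemma 4.2.** *There is $\kappa=O(\log n)$ such that the following hold.*

1. *$\Pr[h\in Z^\varphi]\le\kappa|Z|/m$ for all $h$ and $Z$. The sets $P_h$ are independent when $h$ ranges over a matching.*
2. *If $\theta=\Delta\kappa|Z|m'/m\le1$, then $\Pr[|Z^\varphi|\ge w]\le\theta^{w/(2\Delta)}$.*
3. *The embedding is tame with probability at least $1-2^{-t}$.*
4. *Fix a tame choice of $\varphi$ and the walks. Let $|Z|\le n^{3\gamma}$ and $y\in\mathrm{Sol}(Z^\varphi)$. Then $x|_Z$ lies in $\mathrm{Sol}(Z)$, and it is uniform on that space over the choice of $c$.*
5. *For a tame embedding, $f\approx g$ implies $f^\varphi\approx g^\varphi$.*

*Proof.* (1) The walk for $h$ has independent uniform endpoints. By mixing, its distribution is pointwise at most twice that of a stationary walk. Each step of a stationary walk uses a given edge with probability at most $1/m$. Vertex-disjoint edges of $H$ use independent random choices.

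(2) Any $w$ edges of $H$ contain a matching of size $\lceil w/(2\Delta)\rceil$. Take a union bound over such matchings.

(3) Apply (2) to each single edge of $G$. A given vertex has $t$ or more preimages with probability at most $(m'/m)^t$. Each of these $O(n)$ events has probability at most $4^{-t}$.

(4) The set $P_h$ meets $\partial U$ an odd number of times exactly when $h\in\partial(\varphi^{-1}U)$. Hence
$$x(\partial U)=\mathrm{ch}(U)+\mathrm{ch}(\varphi^{-1}U)+y(\partial(\varphi^{-1}U)).$$
If $U\in\mathcal U(Z)$, then $\partial(\varphi^{-1}U)\subseteq Z^\varphi$ and $|\varphi^{-1}U|=O(t|Z|)\le m'/2$. So the last two terms cancel.

The vector $c$ is uniform on a coset of the cycle space. The projection of the cycle space to $Z$ is the orthogonal complement of the cuts in $Z$. This gives uniformity.

(5) Suppose a consistent assignment forces $f^\varphi$ and $g^\varphi$ to different values. Extend it along the trees obtained from $f$ and $g$. By (4), the values it gives to the queried edges of $G$ are consistent. They force $f$ and $g$ to different values. ∎

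### 4.3. A Switching Lemma for Formulas

Our goal is to collapse a formula whose $\ell$ leaves are decision trees. We use two embeddings. The first turns the leaves into juntas, after a few common queries. The second collapses a formula over juntas.

#### 4.3.1. From Decision Trees to Juntas

The first step is a multi-switching lemma in the sense of [Hås14, PRT21]. Its proof adapts the packing argument of [SBI04].

**Lemma 4.3.** *There is a constant $W$ such that the following holds. Let $g_1,\dots,g_\ell$ be decision trees of depth at most $t$ over $G$, and let $m'\le m/t^3$. With probability at least $1-2\cdot2^{-t}$, the embedding is tame and there is a decision tree $\mathcal T$ of depth at most $t^5$ over $H$ with this property: for every consistent path $\alpha$ of $\mathcal T$, each $g_i^\varphi$ agrees with a $2^W$-junta $g_{i,\alpha}$ on consistent extensions of $\alpha$.*

*Proof.* **Bounding long runs.** Fix a sequence of $t$ of the trees. Let $g$ be the tree, of depth at most $t^2$, that runs them one after another. Put $w=tW$.

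For a tame embedding, run $g^\varphi$ and answer each query uniformly among the consistent answers. Let $\pi$ be a path of $g$ with edge set $Z_\pi$. By Lemma 4.2(4), averaged over $c$, the run follows $\pi$ with probability $1/|\mathrm{Sol}(Z_\pi)|$ if $\pi$ is consistent, and with probability $0$ otherwise. These probabilities sum to $1$ and do not depend on $\varphi$ or the walks.

Such a run reads exactly $Z_\pi^\varphi$. By Lemma 4.2(2) with $\theta\le t^{-1/2}$, the probability that the embedding is tame and the random run reads at least $w$ edges is at most $t^{-w/(4\Delta)}$.

If *some* consistent run reads at least $w$ edges, the random run does so with probability at least $2^{-w}$. So the probability that the embedding is tame and some sequence has such a run is at most
$$\ell^t\,2^{tW}\,t^{-tW/(4\Delta)}\le2^{-t},$$
for a large enough constant $W$. Assume from now on that the embedding is tame and no sequence has such a run.

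**Building the tree.** Let $\alpha$ be the consistent assignment at the current node, with domain $X$. For an edge set $Y$, put
$$\mathrm{rk}(Y|X)=\dim\mathrm{Sol}(X\cup Y)-\dim\mathrm{Sol}(X).$$
This is the dimension of the space of consistent extensions of $\alpha$ to $X\cup Y$. It does not increase when $X$ grows.

Call a path $\pi$ of some $g_i^\varphi$ *long* if $\alpha\cup\pi$ is consistent and $\mathrm{rk}(\pi|X)\ge W$. Take a maximal family of long paths whose ranks add up, meaning that their union $Y$ satisfies $\mathrm{rk}(Y|X)=\sum_\pi\mathrm{rk}(\pi|X)$.

By dimension, the space of extensions of $\alpha$ to $Y$ is the product of the spaces for the individual paths. So the paths are jointly consistent. If there were $t$ of them, they would give a consistent run that reads at least $tW$ edges. Hence there are fewer than $t$, and $|Y|\le t^3$.

We query $Y$, and make every inconsistent node a leaf. By maximality, $\mathrm{rk}(\pi|X\cup Y)<\mathrm{rk}(\pi|X)$ for every long path $\pi$. Ranks start at no more than $t^2$, so no long path remains after $t^2$ rounds.

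At a consistent leaf $\alpha$, remove from $g_i^\varphi$ every query whose answer is determined by $\alpha$ and the earlier answers. What remains has depth less than $W$. It is therefore a $2^W$-junta. ∎

#### 4.3.2. From Formulas over Juntas to Decision Trees

**Lemma 4.4.** *Let $f$ be a formula with at most $\ell$ leaves, each labelled by a $2^W$-junta over $G$. Let $m'\le m/(\sqrt\ell\log^2n)$ and $1\le w_0\le n^{\gamma/2}$. The probability that the embedding is tame and $f^\varphi$ is not locally equal to a decision tree of depth at most $2w_0^3$ is at most $3\cdot4^{-w_0}$.*

*Proof.* Let $Z$ be the set of the $O(\ell)$ edges on which the juntas depend. We regard $f$ as a function on $\mathrm{Sol}(Z)$.

**Fourier expansion.** Choose one set $S$ of minimum size from each class of subsets of $Z$ modulo cuts. The corresponding characters $\chi_S(x)=(-1)^{x(S)}$ form an orthonormal basis for functions on $\mathrm{Sol}(Z)$. Write $f=\sum_S\hat f(S)\chi_S$, so that $\sum_S\hat f(S)^2\le1$.

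Apply (F1) with $\eta=4^{-w}$ and substitute the juntas. This gives $D=O(\sqrt\ell)$ such that, for every $w\ge1$,
$$\sum_{|S|>Dw}\hat f(S)^2\le16^{-w}.\tag{1}$$

Fix a tame choice of $\varphi$ and the walks, and let $Y=Z^\varphi$. Choose coordinates $B\subseteq Y$ such that $\mathrm{Sol}(Y)$ projects bijectively onto $\mathbb F_2^B$. On $\mathrm{Sol}(Y)$, the function $f^\varphi$ becomes a Boolean function $f'$ on this cube.

Let $S'=\{h:|P_h\cap S|\text{ is odd}\}$, a subset of $S^\varphi$. On $\mathrm{Sol}(Y)$ we have $\chi_{S'}=\pm\chi_{S''}$ for a unique $S''\subseteq B$. By Lemma 4.2(4),
$$f'=\sum_S\pm\hat f(S)\,\chi_S(c)\,\chi_{S''},$$
where the signs do not depend on $c$.

The sum of two distinct representatives $S$ is not a cut, so the random variables $\chi_S(c)$ are orthogonal. The expected Fourier weight of $f'$ at level $w$ is therefore $\sum_{S:|S''|=w}\hat f(S)^2$. By (F2), this weight is at least $4^{-w}$ whenever $\deg f'=w$. Averaging over $\varphi$ and the walks, and using (1), we get
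$$\Pr[\text{tame},\ \deg f'=w]\le4^w\Bigl(16^{-w}+\max_{|S|\le Dw}\Pr[\text{tame},\ |S''|\ge w]\Bigr).\tag{2}$$
We show that the maximum is at most $16^{-w}$.

**Clusters.** Let $\bar U$ be the union of all members of $\mathcal U(Y)$, which is itself a member. Add to $Y$ all edges incident with $\bar U$. Call the connected components of the resulting edge set *clusters*. They have two properties.

First, let $U\in\mathcal U(Y)$. Then $\partial U$ is the sum of the cuts of the connected components of $U$. Each of these cuts lies in $Y$ and within one cluster. Hence $\mathrm{Sol}(Y)$ is a product over the clusters, and $S''$ lies in the clusters that meet $S'$.

Second, suppose a cluster contains $v$ edges of $Y$. The vertices of $\bar U$ in this cluster have their boundary among these $v$ edges. By expansion there are $O(v)$ such vertices, so the cluster has $O(v)$ edges in all.

**Counting.** Suppose $|S|\le Dw$ and $|S''|\ge w$. Then the clusters that meet $S'$ contain $v\ge w$ edges of $Y$. Let there be $j\le v$ of these clusters. Choose a *root* edge in $S^\varphi$ from each. The roots are vertex-disjoint, so they extend to a maximal matching among the $v$ edges. This matching has some size $\mu\ge v/(2\Delta)$.

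There are at most $|E(H)|^j/j!$ choices for the roots. Given the roots, the union of the clusters is a subgraph with $O(v)$ edges in which every component contains a root. Since degrees are bounded, there are at most $C^v$ choices for this subgraph and the matching, for some constant $C$.

By Lemma 4.2(1), a fixed matching has its roots in $S^\varphi$ and its other edges in $Y$ with probability at most $(\kappa|S|/m)^j(\kappa|Z|/m)^{\mu-j}$. Put
$$\theta=\max\{\kappa D|E(H)|/m,\ \kappa|Z|/m\}.$$
Our assumptions give $\theta=o(1)$. Since $|S|\le Dv$, the contribution of given $v$ and $j$ is at most
$$C^v\,\frac{v^j}{j!}\,\theta^{v/(2\Delta)}\le\bigl(eC\theta^{1/(2\Delta)}\bigr)^v.$$
The sum over $j\le v$ and $v\ge w$ is at most $16^{-w}$ for large $n$.

Summing (2) over $w\ge w_0$ gives $\Pr[\text{tame},\ \deg f'\ge w_0]\le3\cdot4^{-w_0}$. If $\deg f'<w_0$, then (F2) gives a tree of depth at most $2w_0^3$ that equals $f^\varphi$ on $\mathrm{Sol}(Y)$. ∎

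#### 4.3.3. Combining the Two Steps

Let $G$ and $H$ have $m$ and $m'\le2m/n^\gamma$ vertices, and let $G'$ have $\lfloor m/t^3\rfloor$ vertices. A *double embedding* consists of an embedding of $G'$ in $G$ and an independent embedding of $H$ in $G'$. Since $t^3\sqrt\ell\le n^{\gamma-\gamma^2}$, Lemma 4.3 applies to the first and Lemma 4.4 to the second.

**Lemma 4.5 (Switching Lemma).** *Let $f$ be a formula with at most $\ell$ leaves, each labelled by a decision tree of depth at most $t$ over $G$. With probability at least $1-4\cdot2^{-t}$, both embeddings are tame and the image of $f$ is locally equal to a decision tree of depth at most $t^{16}$ over $H$.*

*Proof.* Apply Lemma 4.3 to the leaves. After the first embedding, $f$ is locally equal to a function that runs $\mathcal T$ and, at a consistent leaf $\alpha$, evaluates a formula $f_\alpha$ with at most $\ell$ junta leaves.

There are at most $2^{t^5}$ such formulas. Apply Lemma 4.4 to each, with $w_0=2t^5$. Except with probability $2\cdot2^{-t}$, the second embedding is tame and every $f_\alpha$ becomes locally equal to a tree of depth at most $16t^{15}$. Attach these trees to the image of $\mathcal T$, which has depth at most $t^6$. The result is locally equal to the image of $f$ by Lemma 4.2(5). ∎

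### 4.4. Evaluating the Proof

**Definition 4.6.** Let $\mathcal S$ be a set of formulas closed under subformulas. An *evaluation* of $\mathcal S$ assigns a function $[A]$ to each $A\in\mathcal S$ such that
$$[0]\approx0,\quad[1]\approx1,\quad[\neg A]\approx\neg[A],\quad[A\circ B]\approx[A]\circ[B]\quad(\circ\in\{\wedge,\vee\}).$$

Lines need not be balanced, so we cannot process them by depth. We use a standard partition of trees by subtree size [GMT88]. What matters here is that it respects connectives.

**Lemma 4.7.** *Let $\mathcal S$ be closed under subformulas, and let $s\ge1$. Suppose we have an evaluation $[\cdot]$ of all formulas of size at most $s$ that arise from a member of $\mathcal S$ by replacing at most one subformula occurrence with a constant. Then $\mathcal S$ has an evaluation $\mathrm{val}$ such that:*

- *if $|A|\le s$, then $\mathrm{val}(A)=[A]$;*
- *otherwise $\mathrm{val}(A)$ is a formula with at most $6|A|/s$ leaves, each labelled by a value of $[\cdot]$.*

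*The same holds with $\approx$ replaced by equality.*

*Proof.* Let the *rank* of $A$ be $\rho=\lceil|A|/s\rceil-1$. For rank $0$, put $\mathrm{val}(A)=[A]$.

A formula of positive rank has at most one child of the same rank. Descending while the rank stays the same, we can write $A=C[B]$. Here $C$ is a context with one hole, $B$ has rank $\rho$, and the children of $B$ have smaller rank. Both $C[0]$ and $C[1]$ have size $|A|-|B|+1\le s$.

Let $b$ be the top connective of $B$ applied to the values $\mathrm{val}$ of its children. Define
$$\mathrm{val}(A)=\begin{cases}[C[0]]\vee(b\wedge[C[1]])&\text{if the hole is under an even number of negations,}\\ [C[1]]\vee(\neg b\wedge[C[0]])&\text{otherwise.}\end{cases}$$
Induction along the path to the hole shows that $[C[0]]$ locally implies $[C[1]]$ in the first case, and conversely in the second. So in both cases
$$\mathrm{val}(A)\approx\text{“if }b\text{ then }[C[1]]\text{ else }[C[0]]\text{”}.\tag{3}$$

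We check the condition for the top connective of $A$. For rank $0$ it is inherited from $[\cdot]$. If $A=B$, then (3) says that $\mathrm{val}(A)\approx b$, as required.

Otherwise, say $A=A_1\circ A_2$ with $B$ inside $A_1$. Then $A_1=C_1[B]$ has the same $B$, the formula $A_2$ has rank $0$, and $[C[i]]\approx[C_1[i]]\circ[A_2]$ for $i=0,1$. Now (3) gives $\mathrm{val}(A)\approx\mathrm{val}(A_1)\circ\mathrm{val}(A_2)$. Negation is treated in the same way.

The ranks of the children of $B$ are each less than $\rho$ and sum to at most $\rho$. The definition adds two leaves to those for the children, and a child of rank $0$ contributes one leaf. By induction there are at most $6\rho-2$ leaves when $\rho\ge1$. ∎

*Proof of Theorem 4.1.* Put $t_j=\lceil n^{\delta_0}\rceil^{16^j}$, so that $t_d\le n^{\gamma^2}$. Put $s_j=t_0\lfloor\ell/6\rfloor^j$. Then
$$s_d\ge n^{(2-8\gamma)(1-5\gamma)}/8^d\ge n^{2-18\gamma}\ge n^{2-\varepsilon}.$$

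Suppose there is a refutation of line size at most $n^{2-\varepsilon}$ with at most $2^{t_0/2}$ lines. Replace any variables that do not occur in the CNF by $0$.

Let $\mathcal S_j$ consist of the formulas obtained from a subformula of a line by replacing at most $d-j$ subformula occurrences with constants. This set is closed under subformulas, and $|\mathcal S_j|\le2^{t_0/2}(3n^2)^{d+1}$.

**Induction Hypothesis.** The members of $\mathcal S_j$ of size at most $s_j$ have an evaluation by decision trees of depth at most $t_j$, over the graph with $\lceil n^{1-j\gamma}\rceil$ vertices. In it, $[A]\approx1$ for every line $A$ that is a clause of the CNF.

**Base Case.** Let $[A]$ be the function that $A$ computes. A clause for a vertex $v$ is true on $\mathrm{Sol}(\partial v)$.

**Inductive Step.** Apply Lemma 4.7, with $s=s_j$, to the members of $\mathcal S_{j+1}$ of size at most $s_{j+1}$. Each $\mathrm{val}(A)$ is a formula with at most $\ell$ leaves, labelled by trees of depth at most $t_j$.

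By Lemma 4.5 and a union bound over $\mathcal S_{j+1}$, some tame double embedding makes every $\mathrm{val}(A)$ locally equal to a tree of depth at most $t_j^{16}=t_{j+1}$. Take this tree as the new $[A]$. All required local equalities are preserved by Lemma 4.2(5). Clauses keep the value $1$ because their size is at most $s_j$.

**Contradiction.** At $j=d$, every subformula of every line has a value. For a rule schema $P$ instantiated by $A_1,\dots,A_k$, Definition 4.6 gives
$$[P(A_1,\dots,A_k)]\approx P([A_1],\dots,[A_k]).$$
The rules are sound and have constant size. So if the premises of an inference have value $\approx1$, then so does its conclusion. Hence every line has value $\approx1$. The last line is $0$, a contradiction. The lower bound follows with $\delta=\delta_0/2$.

**Upper Bound.** Fix a balanced binary tree with $O(n)$ leaves, among them the edges of $G_n$. For an edge set $S$, let $\mathrm{Par}_S$ be the usual De Morgan parity formula along this tree, with all leaves outside $S$ set to $0$. It has size $O(n^2)$.

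The equivalence $\mathrm{Par}_{S\triangle S'}\leftrightarrow(\mathrm{Par}_S\oplus\mathrm{Par}_{S'})$ is derived from the leaves up. Each node uses one instance of a fixed derivation, with lines of size $O(n^2)$. The equation $\mathrm{Par}_{\partial v}=\mathrm{ch}(v)$ follows from the clauses by a case analysis on $\Delta$ variables. Adding the vertex equations one at a time yields $\mathrm{Par}_\emptyset=1$, which is refuted by evaluating it. ∎

## 5. Frege+∀-Red Requires Almost Cubic Lines

Theorem 4.1 also holds for Frege+∀red, since a CNF is a purely existential QBF. We now use quantifiers to reach a larger exponent, and we allow semantic inferences. The parameters of this section are independent of those in Section 4.

### 5.1. Responsible Lines

Say that $\exists x\forall u\exists y\,\phi$ has *response function* $h$ if, for every $a$, the CNF $\phi(a,b,\cdot)$ is unsatisfiable exactly when $b=h(a)$. A formula $L(x,u)$ is *responsible* for $a$ if $L(a,\cdot)$ is false at $h(a)$ and nowhere else.

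The following lemma is a form of the size–cost–capacity argument of [BBH19].

**Lemma 5.1.** *In every semantic refutation, each $a$ has a responsible reduced line.*

*Proof.* Reduced lines do not contain $y$. Let $L$ be the first reduced line for which $L(a,\cdot)$ is not identically true. Such a line exists, since otherwise any satisfying assignment of $\phi$ with $x=a$ would satisfy all lines.

The conclusions of all reductions before $L$ are identically true under $x=a$. So every satisfying assignment of $\phi$ with $x=a$ satisfies $L$. Hence $L(a,b)$ is true for all $b\ne h(a)$, and it must be false at $h(a)$. ∎

For tables $T=(T_1,\dots,T_r)$ with $T_i:[M]\to\{0,1\}$, put $h_T(e)=(T_1(e_1),\dots,T_r(e_r))$. Here $M\ge4$ is a power of two. A *predictor* is a function $P:[M]^r\to\{0,1\}^r$. Its *success* is $\Pr_e[P(e)=h_T(e)]$, for uniform $e$. The next lemma uses the moment method for direct products (cf. [IK10]).

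**Lemma 5.2.** *For any family of at most $2^{rM/25}$ predictors, there is $T$ against which each of them has success at most $2^{-r/2}$.*

*Proof.* Choose $T$ at random, fix $P$, and sample $\tau=M/4$ independent inputs. Each of the $r\tau$ table entries they address is new with conditional probability at least $3/4$. A new entry is predicted correctly with probability $1/2$. The $\tau$-th moment of the success is therefore at most $(5/8)^{r\tau}\le2^{-2r\tau/3}$.

By Markov's inequality, the success exceeds $2^{-r/2}$ with probability at most $2^{-rM/24}$. Take a union bound over the family. ∎

These two lemmas already limit how far the simulations of [CS24] can be economised.

**Corollary 5.3.** *There is a constant $c>0$ such that, for all large $r\le M$, some false QBF with $O(r\log M)$ variables and $K=rM+1$ clauses has these properties.*

1. *It has long-distance Q-resolution and Merge Resolution refutations with $O(K)$ steps.*
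2. *Every eFrege+∀red refutation with fewer than $2^{r/2}$ lines has a line that, together with the extension definitions it depends on, has size at least $cK/\log K$.*

*Proof.* Use the prefix $\exists e\,\forall u_1\dots u_r\,\exists y_1\dots y_r$, with each $e_i$ written in binary. Take the clause $y_1\vee\dots\vee y_r$ and, for all $i$ and $k\in[M]$, the clause
$$(e_i\ne k)\vee(u_i\ne T_i(k))\vee\neg y_i.$$
The response function is $h_T$.

For (1), resolve the clauses for each $i$ on the bits of $e_i$, merging on $u_i$ where needed. Then resolve with the long clause and, in long-distance Q-resolution, reduce.

For (2), unfolding the extension variables gives a semantic refutation whose lines are circuits. Each circuit $L(e,u)$ defines a predictor, which outputs the unique falsifying $u$ when there is one. For small $c$, there are at most $2^{rM/25}$ circuits of size $cK/\log K$. Choose $T$ by Lemma 5.2 and apply Lemma 5.1. ∎

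With $M=r^k$ for a constant $k$, the bound $2^{r/2}$ is exponential in a root of the formula size.

### 5.2. Shrinkage from a Short Seed

To allow lines larger than the QBF we follow Andreev [And87]. The tables become existential variables, and their addresses are hidden in parities.

There is one extra difficulty. A line also reads the universal variables, so these must be restricted too, in a way that agrees with the winning response. We therefore let the response itself describe a pseudorandom restriction.

Fix a constant $d$. Let $Q$ be a large power of two and $m=Q^{d+21}$. We restrict $2m$ variables in $d+1$ independent rounds.

In each round, every variable receives a uniform value bit and is *kept* with a given probability. This probability is $1/Q$ in the first $d$ rounds and $Q^{-9}$ in the last. Within a round the choices are $Q^9$-wise independent. They are obtained by evaluating a random polynomial of degree less than $Q^9$ over a binary field of size $m^{O(1)}$. The *seed* $\sigma$ lists the $d+1$ polynomials and has $O(Q^9\log m)$ bits.

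The restriction $\rho_\sigma$ fixes a variable to its value bit from the first round in which it is not kept. Variables kept in all rounds *survive*. The next lemma uses the methods of [IMZ19, KRT17].

**Lemma 5.4.** *There is a constant $C$ such that the following holds for every formula $f$ of size $s$. Except with probability $(d+1)2^{-Q}$, the function $f|_{\rho_\sigma}$ is computed by a decision tree of depth less than $Q$ whose leaves are labelled by formulas of size at most $\max\{Q^2,\ s(C/Q^2)^d\}$.*

*Proof.* Fix $\beta\in\{0,1\}^Q$ and process the first $d$ rounds in order. If the current formula has size at most $Q^2$, we just restrict it. Otherwise let its size be $S$. Lemma 4.7, with equality, writes it as a combination of $K\le6S/Q^2$ pieces, each of size at most $Q^2$.

Call a variable *heavy* if it occurs in more than $K/Q^6$ pieces. There are at most $Q^8$ heavy variables. *Expose* each of them by revealing its choices in all remaining rounds. If it does not survive, substitute its eventual value. If it survives, substitute the next bit of $\beta$. Then apply the current round to the other variables.

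Let $X_i\le Q^2$ be $\mathrm L$ of the $i$th restricted piece. At most $dQ^8$ variables are ever exposed. So, conditioned on everything revealed so far, the round is still $2Q^3$-wise independent on unexposed variables. By (F3), $\mathbb E X_i=O(1)$.

Each piece shares an unexposed variable with at most $K/Q^4$ pieces. Expand $\mathbb E(\sum_iX_i)^{2Q}$ as a sum over sequences of indices. An index whose piece shares no unexposed variable with an earlier piece contributes an independent factor. At each position, the other indices number at most $2QK/Q^4$, and we bound their factors by $Q^2$. Hence
$$\mathbb E\Bigl(\sum_iX_i\Bigr)^{2Q}\le\bigl(O(K)+2K/Q\bigr)^{2Q}.$$
By Markov's inequality, $\sum_iX_i=O(K)$ except with probability $4^{-Q}$. The restricted function then has a formula of size at most $CS/Q^2$.

Each newly exposed variable is kept in the last round with conditional probability $Q^{-9}$. So $Q$ or more exposed variables survive with probability at most $(d/Q)^Q\le4^{-Q}$.

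A union bound over the rounds and over $\beta$ gives the stated probability. The exposed survivors form the queries of the decision tree, and the strings $\beta$ give its branches. ∎

### 5.3. The Lower Bound

Put $r=Q^2$ and $M=m/r$. The outer existential variables are $m$ table bits $T$ and $m$ further bits $z$. There are $m$ universal variables $u$.

Split $z$ into $Q^{10}$ equal blocks. The parities of these blocks specify a seed $\sigma$ and an address $e\in[M]^r$, with some parities unused. Split $u$ into $r$ equal blocks. The restriction $\rho_\sigma$ acts on $(z,u)$.

For $v\in\{0,1\}^r$, define an assignment $u(\sigma,v)$ as follows. Variables fixed by $\rho_\sigma$ take their fixed values. The first survivor in the $i$th block, if there is one, takes the value $v_i$. All other survivors take the value $0$.

Let $\Phi_Q$ be the QBF $\exists T,z\,\forall u\,\exists y\,\phi$, where $\phi$ encodes a circuit for
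$$u\ne u(\sigma,h_T(e)).$$
Evaluating the polynomials at all positions takes $mQ^9(\log m)^{O(1)}$ gates, and the rest takes $O(m)$. So $\Phi_Q$ is an explicit false QBF whose size $N$ satisfies $m\le N\le mQ^{10}$.

**Theorem 5.5.** *For every $\varepsilon>0$ there are $d$ and $\delta>0$ such that, for large $Q$, every semantic refutation of $\Phi_Q$ whose reduced lines have size at most $N^{3-\varepsilon}$ has at least $2^{N^\delta}$ lines. In contrast, $\Phi_Q$ has an eFrege+∀red refutation of polynomial size and line size $O(N)$.*

*Proof.* Choose $d$ with $\varepsilon(d+21)\ge73$. For $s\le N^{3-\varepsilon}$ we have
$$s(C/Q^2)^d\le C^dm^{1-\varepsilon}Q^{72}=O(m/Q).$$
So the leaf formulas in Lemma 5.4 have size $O(m/Q)$.

**Choosing the tables.** Consider pairs $(\psi,\alpha)$, where $\psi(e,v)$ is a formula of size $O(m/Q)$ and $\alpha$ is a partial assignment to $v$. Such a pair defines a predictor. On input $e$, it outputs the unique $v$ that extends $\alpha$ and falsifies $\psi(e,v)$, and it outputs $0$ if there is no unique such $v$.

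There are $2^{O(m\log m/Q)}\le2^{rM/25}$ such pairs. Fix $T$ by Lemma 5.2.

**Choosing the parities.** Choose $\sigma$ and $e$ uniformly and independently. Call $\sigma$ *good* if every block of $z$ and of $u$ contains a survivor.

Every block has at least $Q^{d+11}$ variables. They survive $Q^9$-wise independently, each with probability $Q^{-d-9}$. By truncated inclusion–exclusion, a block has no survivor with probability at most $\exp(-Q^2)+(Q^2)^k/k!$, where $k=Q^9$. Hence $\sigma$ is good with probability at least $1-2^{-Q}$.

For good $\sigma$, define $z(\sigma,e)$ as follows. Fixed variables take their values from $\rho_\sigma$. Survivors take the value $0$, except for the first survivor in each block. That variable is set so that the block parities spell out $(\sigma,e)$, with unused parities $0$. The winning response to $(T,z(\sigma,e))$ is then $u(\sigma,h_T(e))$.

**Bounding one line.** Let $L$ be a reduced line. Apply Lemma 5.4 to $L(T,\cdot,\cdot)$, and fix a good $\sigma$ for which the lemma succeeds.

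Every coordinate of $z(\sigma,e)$ and $u(\sigma,v)$ is a constant or a literal in the bits of $(e,v)$. Hence
$$g(e,v)=L\bigl(T,z(\sigma,e),u(\sigma,v)\bigr)$$
is computed by a decision tree with at most $2^Q$ leaves, each labelled by a formula of size $O(m/Q)$.

Suppose $L$ is responsible for $(T,z(\sigma,e))$. The map $v\mapsto u(\sigma,v)$ is injective, so $g(e,\cdot)$ is false only at $h_T(e)$. Take the leaf reached by $(e,h_T(e))$. Let $\psi$ be its formula, and let $\alpha$ be the values of the bits of $v$ queried on its path. For every $v$ that extends $\alpha$, the input $(e,v)$ reaches the same leaf. So the predictor $(\psi,\alpha)$ is correct on $e$.

By the choice of $T$, this happens for at most a $2^{Q}2^{-r/2}$ fraction of all $e$. In total, the probability that $\sigma$ is good and $L$ is responsible is at most
$$(d+1)2^{-Q}+2^{Q-Q^2/2}.$$
By Lemma 5.1, some reduced line is responsible whenever $\sigma$ is good. So there are $\Omega(2^Q)$ reduced lines. Since $Q\ge N^{1/(d+31)}$, the lower bound follows.

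**Upper bound.** Use extension variables to copy the circuit for the response to the left of $u$, with outputs $w_i$. Comparing the two circuits gate by gate yields $\bigvee_i(u_i\oplus w_i)$. Remove the disjuncts from right to left, with two reductions each, as in [BBCP20, CS24]. ∎

No super-cubic formula lower bound is known for QBF evaluation. The next proposition shows that raising the exponent in Theorem 3.1 or Theorem 5.5, for semantic refutations, would give one.

**Proposition 5.6.** *Suppose QBF evaluation on $n$-bit inputs has formulas of size $n^{c+o(1)}$. Then every false QBF of size $N$ has a semantic refutation with $O(N)$ lines, each of size at most $N^{c+o(1)}$.*

*Proof.* Let $x_1,\dots,x_k$ be the variables in prefix order. Let $V_i(x_1,\dots,x_i)$ be the truth value of the QBF that remains after these variables are assigned. The assignment can be recorded in the signs of unit clauses. So $V_i$ is a projection of QBF evaluation on $O(N\log N)$ bits.

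The matrix implies $V_k$. If $x_i$ is existential, then $V_i$ implies $V_{i-1}$. If $x_i$ is universal, then $V_{i-1}$ follows from the two reductions of $V_i$. Finally, $V_0=0$. ∎

## 6. Conclusion

Removing extension variables from a Frege-based certificate format has a provable cost. Already for Tseitin formulas, short refutations need almost quadratic lines, however deep those lines are and however often they are reused. With quantifiers, almost cubic lines can be necessary even when propositional reasoning is free.

Several questions remain. Theorem 4.1 depends on the De Morgan basis, since Tseitin formulas are easy with parity gates. An analogue for the full binary basis would need other formulas. So would any propositional bound beyond line size $n^2$. The exponent $\delta$ in our proof is very small, and the true trade-off between line size and number of lines is open. Superpolynomial lower bounds for Frege, Frege+∀red and eFrege+∀red with unrestricted lines also remain open.
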